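\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vol}{\operatorname{vol}}

\title{Energy surfaces in $\R^4$ with exactly two ergodic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smoothly embedded three-sphere in the standard symplectic $\R^4$ whose characteristic flow has exactly two ergodic invariant probability measures. This is the least possible number, by a theorem of Ginzburg and Niche, and it answers a question of Prasad in the negative. The flow has a single minimal set and no periodic orbits. The proof rests on a smooth Hamiltonian plug with a uniquely ergodic invariant set, which we obtain by combining an area-preserving form of Kuperberg's self-insertion with renormalization.
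\end{abstract}

\section{Introduction}

A Hamiltonian flow on a compact regular energy surface preserves a smooth volume, and a basic problem in symplectic dynamics is to decide what else it must preserve. It need not have a periodic orbit, even in $\R^4$. After the $C^2$ example of Ginzburg and G\"urel \cite{GG}, a smooth counterexample to the Hamiltonian Seifert conjecture in this dimension was recently found by Gonz\'alez-Prieto, Miranda, Peralta-Salas and Ramos \cite{GMPR}. Weaker invariant objects do always exist. Fish and Hofer \cite{FH} proved that a compact energy surface in $\R^4$ is never minimal, and Ginzburg and Niche \cite{GN} proved that it is never uniquely ergodic.

In many situations there are at least three ergodic measures. Indeed, two closed orbits give two such measures, and the volume has an ergodic component different from both. This applies to every energy surface of contact type, by Cristofaro-Gardiner and Hutchings \cite{CGH}, and to almost every compact regular level of an arbitrary Hamiltonian on $\R^4$, by Prasad \cite[Theorem 3]{Pr}. The Anosov--Katok method produces examples with exactly three \cite{Ka,FK,AGZ}. Prasad asked whether every compact regular energy surface in $\R^4$ carries at least three ergodic measures \cite[Section 1.3]{Pr}. In this paper we show that the answer is no.

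\paragraph{Energy surfaces with few ergodic measures.}
A \emph{Hamiltonian structure} on an oriented three-manifold is a nowhere vanishing closed two-form $\omega$. Given a volume form $\vol$, the equation $\iota_{X_\omega}\vol=\omega$ defines a volume-preserving vector field, whose flow is the \emph{characteristic flow}. A hypersurface $M\subset\R^4$ inherits a Hamiltonian structure from the symplectic form. If $M$ is a regular level of a Hamiltonian, the Hamiltonian flow on $M$ is a time change of the characteristic flow. By an \emph{ergodic measure} we always mean an ergodic invariant Borel probability measure. Their number is unaffected by time changes.

\begin{theorem}\label{thm:main}
There is a smoothly embedded three-sphere in $\R^4$ whose characteristic flow has exactly two ergodic measures. One is the normalized volume, and the support of the other is the only minimal set of the flow. There are no closed orbits.

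More generally, for every integer $k\geq2$ there is a smoothly embedded three-sphere in $\R^4$ with no closed orbits and exactly $k$ ergodic measures.
\end{theorem}

Every closed connected hypersurface in $\R^4$ is a regular level of a proper smooth Hamiltonian. Together with \cite{GN}, Theorem~\ref{thm:main} therefore determines all the finite values that the number of ergodic measures on a compact regular energy surface in $\R^4$ can take.

\paragraph{A uniquely ergodic plug.}
Let $\D\subset\R^2$ be a closed round disk with its standard area form $\sigma$, and let $\B=\D\times[0,1]$, with vertical coordinate $z$ and volume form $dz\wedge\sigma$. A \emph{box structure} is a Hamiltonian structure $\omega=\sigma+d\beta$ on $\B$, where $\beta$ has compact support in the interior. Near $\partial\B$ we have $X_\omega=\partial_z$. We write $\Lambda(\omega)$ for the compact set of points whose orbits stay in $\B$ for all time.

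\begin{theorem}\label{thm:plug}
Let $Z$ be a non-empty finite subset of the interior of $\D$. There is a smooth box structure $\omega$ with the following properties.
\begin{enumerate}[(1)]
\item If the orbit of $(x,0)$ reaches the top of $\B$, it does so at $(x,1)$.
\item The orbits starting in $Z\times\{0\}$ never reach the top.
\item The set $\Lambda(\omega)$ has zero volume, contains no closed orbit, and carries exactly one invariant probability measure.
\end{enumerate}
Suppose in addition that $(\B,\sigma)$ is a flow box in a hypersurface $M$ of a symplectic four-manifold. Then $\omega$ can be chosen to be induced by an embedding of $M$ that is arbitrarily $C^0$-close to the inclusion and agrees with it outside $\B$.
\end{theorem}

Plugs go back to Wilson \cite{Wi}. In the conservative plugs of \cite{GK,GG,GMPR}, property (1) is obtained by stacking a trap and its mirror image. Each half then contains a compact invariant set, so a closed manifold containing such a plug has at least three ergodic measures. K.~Kuperberg \cite{KK} intertwined the two halves of Wilson's plug by inserting the plug into itself. Her plug, however, traps an open set of orbits \cite{Ma}, and so it cannot preserve a volume.

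We construct $\omega$ as a limit of plugs with exactly two closed orbits. At each step, a $C^\infty$-small perturbation destroys these two orbits and creates two new ones. Each new orbit winds many times around \emph{both} old orbits, in the same proportions, so the two new periodic measures are almost equal.

The step has two ingredients. The first is an amplification result (Proposition~\ref{prop:amp}): a small perturbation of a degenerate Wilson plug lets all orbits through and applies to them any prescribed Hamiltonian diffeomorphism of a thin band. This is a variant, with control of every orbit through the plug, of the renormalization in \cite{GMPR}. The mechanism of realizing shears in slow regions, approximating to high order, and correcting the error appears there; see \cite{BGH,Tu} for earlier related ideas. We give a complete proof of the version that we need.

The second ingredient is a pair of transverse strips on which such a diffeomorphism creates a new plug. The main difficulty is that the new plug must come with a pair of strips of the same kind, so that the step can be repeated. We show that a suitable self-inserted pair reproduces itself (Proposition~\ref{prop:rep}). The bookkeeping by nested passages and monotone levels is modeled on Kuperberg's argument \cite{KK,Gh}. In our setting the nesting has bounded depth at every step, which makes it compatible with the preservation of area.

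\paragraph{Conservative flows on the three-sphere.}
Taubes \cite{Ta} proved that an exact volume-preserving vector field with non-zero helicity on a closed three-manifold is not uniquely ergodic. By Stokes' theorem, the helicity of a closed hypersurface in $\R^4$ is a non-zero multiple of the enclosed volume. Theorem~\ref{thm:main} thus shows that Taubes' bound is also sharp.

\begin{corollary}
Every volume form on $S^3$ is preserved by a smooth nowhere vanishing vector field with non-zero helicity, no periodic orbits, a single minimal set, and exactly two ergodic measures.
\end{corollary}

\paragraph{Organization of the paper.}
In Section~\ref{sec:prelim} we fix notation and recall the example with three ergodic measures. Section~\ref{sec:plug} proves Theorem~\ref{thm:plug}, assuming the amplification result. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:main}, and the amplification result is proved in Section~\ref{sec:amp}.

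\section{Preliminaries}\label{sec:prelim}

\subsection{Area-preserving maps}

Let $\T=\R/\mathbb Z$. On $\R^2$ and $\T\times\R$ we use coordinates $(s,y)$ and the area form $dy\wedge ds$. A Hamiltonian $H$ generates the vector field $X_H=H_y\partial_s-H_s\partial_y$. The time-one map of the Hamiltonian $y$ is
\[
R(s,y)=(s+1,y).
\]
For a map $\psi$ and a number $w>0$, we write $\psi_w$ for the conjugate of $\psi$ by the rescaling $(s,y)\mapsto(s,wy)$. If $\psi$ is generated by $H(s,y,t)$, then $\psi_w$ is generated by $wH(s,y/w,t)$.

Let $S$ be an open rectangle or an open annulus. We denote by $\Ham(S)$ the group of time-one maps of compactly supported time-dependent Hamiltonians. For a rectangle, it contains every compactly supported area-preserving diffeomorphism. We use the following standard consequence of the theory of generating functions and the vanishing of the compactly supported flux; see \cite[Chapters 9 and 10]{MS}.

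\begin{lemma}\label{lem:small}
Consider elements $\phi\in\Ham(S)$ supported in a fixed compact set and converging to the identity in $C^\infty$. They are generated by Hamiltonians that are supported in a fixed compact set and converge to zero in $C^\infty$. If $\phi-\id=O(\varepsilon)$ in every $C^r$ norm, the Hamiltonians can be taken to be $O(\varepsilon)$ in every $C^r$ norm.
\end{lemma}

\subsection{Box structures and jumps}

A box structure is \emph{trivial} if each of its orbits runs from $(x,0)$ to $(x,1)$ for some $x\in\D$. By compactness, its orbits then have bounded length. For any box structure, $\M(\omega)$ denotes the set of invariant probability measures on $\Lambda(\omega)$. Distances between measures are taken in the Wasserstein metric, which induces the weak$^*$ topology.

A \emph{transversal} is a compact surface $S$, embedded in the interior of $\B$ and transverse to $X_\omega$. For $A\subset S$, let $f_{\omega,A}$ be the first return map to $A$. It is injective and only partially defined.

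Let $\psi$ be a Hamiltonian diffeomorphism compactly supported in the interior of $S$. The flow gives a thin box $S\times[-\varepsilon,0]$ ending at $S$, with last coordinate $\zeta$, on which $\omega$ is the pullback of $\omega|_S$. Replace $\omega$ there by
\begin{equation}\label{eq:jump}
\omega|_S-dH\wedge d\zeta,
\end{equation}
where $H$ is supported in the interior of the thin box and generates $\psi$, with $\zeta$ as time. We denote the resulting box structure by $\omega^\psi$ and say that it is obtained by the \emph{jump} $\psi$. An orbit that would have arrived at $x\in S$ now arrives at $\psi(x)$. In particular,
\[
f_{\omega^\psi,A}=\psi\circ f_{\omega,A}\qquad\text{if }\operatorname{supp}\psi\subset A\subset S.
\]
The choices of $\varepsilon$ and $H$ affect neither these return maps nor triviality. By Lemma~\ref{lem:small}, a $C^\infty$-small jump with support in a fixed compact set changes $\omega$ by the differential of a $C^\infty$-small one-form supported near $S$.

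\subsection{Double strips}

Let $Q=[a,b)\times[-\rho,\rho]$, where $a$ and $b$ are integers with $b-a\geq4$.

\begin{defi}
A \emph{double strip} modeled on $Q$ is a pair of disjoint transversals, each parametrized by $\overline Q$ in such a way that $\omega$ pulls back to a constant multiple of $dy\wedge ds$. We write $x^+$ and $x^-$ for the two images of $x\in Q$, and identify the double strip with the set $Q^+\sqcup Q^-$.
\end{defi}

Let $E=[a,a+1)\times[-\rho,\rho]$, which we identify with $\T\times[-\rho,\rho]$. The first coordinate of a point of $E$ is its \emph{angle}. Points of $E^+$ are \emph{entries}, and points of $E^-$ are \emph{exits}.

An area-preserving diffeomorphism $T$ of $\R\times[-\rho,\rho]$ is \emph{admissible} if it equals $R$ outside a compact subset of $(a+1,b-2)\times(-\rho,\rho)$. It defines a map $\Pi_T$ on the double strip. For $x=(s,y)$, set
\[
\Pi_T(x^+)=\begin{cases}(Tx)^+&\text{if }s<b-1,\\ x^-&\text{if }s\geq b-1,\end{cases}
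\qquad
\Pi_T(x^-)=(T^{-1}x)^-\quad\text{if }s\geq a+1.
\]
This is a bijection from the complement of the exits to the complement of the entries. We have
\[
\Pi_T=\psi[T]\circ\Pi_R,\qquad\text{where }\ \psi[T]=\begin{cases}TR^{-1}&\text{on }Q^+,\\ T^{-1}R&\text{on }Q^-.\end{cases}
\]
The map $\psi[T]$ is a compactly supported Hamiltonian diffeomorphism that fixes all entries and exits.

The \emph{passage} of $p\in E$ is the $\Pi_T$-orbit of $p^+$. If it is finite, it follows the $T$-orbit of $p$ forwards in $Q^+$ and then backwards in $Q^-$, and it ends at $p^-$. We call $T$ \emph{progressive} if it strictly increases the coordinate $s$ at every point. In that case the passages have bounded length and partition the double strip.

\subsection{An energy surface with three ergodic measures}

\begin{theorem}[\cite{Ka,FK,AGZ}]\label{thm:three}
There is a smooth star-shaped hypersurface in $\R^4$ with exactly three ergodic measures: the normalized volume and the measures carried by two closed orbits.
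\end{theorem}

This is the example recalled in \cite[Section 1.1]{Pr}. One way to obtain it is as follows. Fayad and Katok \cite[Section 3]{FK} construct an area-preserving diffeomorphism of the disk whose only ergodic measures are the area, the Dirac mass at the center, and the length measure on the boundary. Albers, Geiges and Zehmisch \cite[Theorem 1.2]{AGZ} realize it as the return map of a Reeb flow of the standard contact structure on $S^3$, and hence on a star-shaped hypersurface. Up to a time change, this flow is the suspension of the disk map with its boundary torus collapsed to a closed orbit.

\section{A uniquely ergodic plug}\label{sec:plug}

Throughout this section the finite set $Z\subset\D$ is fixed.

\subsection{Self-inserted double strips}

Let $D$ be a double strip modeled on $[0,20)\times[-\rho,\rho]$.

\begin{defi}
\emph{Insertion data} consist of numbers $s_1\in[2,3)$, $s_2\in[4,5)$, $s_0\in[8,9)$, six points $e_j^\pm\in\T$ for $j=0,1,2$, a number $\delta>0$, and a smooth function $g:[-\delta,\delta]\to[0,\infty)$ that vanishes near $0$. Let $J_j$ and $L_j^\pm$ be the closed arcs in $\T$ of radius $\delta$ centered at $s_j$ and $e_j^\pm$. We require that:
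\begin{itemize}
\item[-] $e_0^+=s_1$ and $e_0^-=s_2$ in $\T$, so that $L_0^+=J_1$ and $L_0^-=J_2$;
\item[-] the seven arcs $J_0$ and $L_j^\pm$ are pairwise disjoint.
\end{itemize}
\end{defi}

These conditions imply that
\begin{equation}\label{eq:acyclic}
L_j^\pm\cap J_i\neq\varnothing\quad\Longrightarrow\quad j=0\ \text{ and }\ i\neq0.
\end{equation}
The \emph{face} $F\subset D$ is the set of points $(s_j+u,y)^\pm\in D$ with $|u|\leq\delta$ and $y-g(u)\geq-\rho$. Define an injective map $\kappa:F\to E$ by
\[
\kappa\big((s_j+u,y)^\pm\big)=\big(e_j^\pm+u,\ y-g(u)\big).
\]
Points of $E\setminus\kappa(F)$ are called \emph{free}. For admissible $T$, define $\Phi_T$ by
\[
\Phi_T(q)=\kappa(q)^+\quad\text{and}\quad\Phi_T(\kappa(q)^-)=\Pi_T(q)\qquad\text{for }q\in F,
\]
and by $\Phi_T=\Pi_T$ elsewhere. This is a bijection from the complement of the free exits to the complement of the free entries, and $\Phi_T=\psi[T]\circ\Phi_R$.

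We say that $p\in E$ \emph{calls} $p'\in E$ if the passage of $p$ contains a point $q\in F$ with $\kappa(q)=p'$.

\begin{lemma}\label{lem:stack}
Suppose that $T$ is progressive and that chains of successive calls have bounded length. Then $D$ is partitioned into finite $\Phi_T$-orbits, one running from $p^+$ to $p^-$ for each free $p$. This orbit is obtained from the passage of $p$ by inserting the passage of $\kappa(q)$ after each point $q\in F$, and repeating this recursively.
\end{lemma}

\begin{proof}
By induction on the length of the longest chain starting at $p\in E$, the orbit of $p^+$ reaches $p^-$ in the way described. Every point of $D$ lies in exactly one passage, and every non-free point of $E$ is called at exactly one point of $F$. Since chains have bounded length, every passage descends from a unique free point.
\end{proof}

The lemma applies to $T=R$. In that case $s$ is constant modulo $1$ along each passage, so by \eqref{eq:acyclic} a chain contains at most two calls.

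\begin{defi}\label{def:self}
Let $\omega^\circ$ be a trivial box structure. The double strip $D$ is \emph{self-inserted} for $\omega^\circ$ if, for some insertion data:
\begin{enumerate}[(i)]
\item $f_{\omega^\circ,D}=\Phi_R$ wherever $\Phi_R$ is defined;
\item every orbit starting in $Z\times\{0\}$ contains an entry $(\theta,0)^+$ with $\theta$ outside the six arcs $L_j^\pm$.
\end{enumerate}
We fix one such $\theta$ for each point of $Z$ and call these the \emph{marked angles}.
\end{defi}

\begin{lemma}\label{lem:trivial}
Let $D$ be self-inserted for $\omega^\circ$, and let $T$ satisfy the hypotheses of Lemma~\ref{lem:stack}. Then $(\omega^\circ)^{\psi[T]}$ is trivial, and the orbit of each point $(x,0)$ contains the same free entries as before.
\end{lemma}

\begin{proof}
Every point of $D$ other than a free entry is in the image of $\Phi_R$. So an orbit coming from the bottom of $\B$ or from a free exit can next meet $D$ only at a free entry. By Lemma~\ref{lem:stack}, both before and after the jump, it then leaves through the corresponding free exit, and these excursions cover $D$.
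\end{proof}

\begin{lemma}\label{lem:initial}
The vertical structure $\sigma$ on $\B$ has a self-inserted double strip.
\end{lemma}

\begin{proof}
Choose insertion data with $\delta$ and $g$ small and $g(\pm\delta)>0$. Center the coordinates of $\R^2$ at an interior point of $\D\setminus Z$. We will construct an area-preserving immersion $\pi:\T\times[-\rho,\rho]\to\operatorname{Int}\D$ and a smooth family of intervals $I(\theta)=[a(\theta),b(\theta)]\subset(0,1)$, for $\theta\in\T$. The double strip is then defined by
\[
(s,y)^+=\Big(\pi(s,y),\ a+\tfrac{s+1}{50}(b-a)\Big),\qquad
(s,y)^-=\Big(\pi(s,y),\ b-\tfrac{s+1}{50}(b-a)\Big),
\]
where $a$ and $b$ are evaluated at $s$. The passage of $(\theta,y)$ for $T=R$ lies, in increasing order, on the vertical segment $\{\pi(\theta,y)\}\times I(\theta)$.

On the seven arcs, set
\begin{gather*}
\pi(s_0+u,y)=(u,y),\qquad \pi(e_0^\pm+u,y)=(u,y+g(u)),\\
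\pi(e_j^\pm+u,y)=(u,y+2g(u))\quad\text{for }j=1,2.
\end{gather*}
Then $q$ and $\kappa(q)^+$ lie on the same vertical line for every $q\in F$. Take $I$ constant on each of the seven arcs. Choose it first on $J_0$, then on $L_0^\pm$, and then on the other four. On $L_j^\pm$, require it to lie strictly between the height of $(s_j+u,0)^\pm$ and that of its image under $\Pi_R$, for all $|u|\leq\delta$.

Over these arcs, the points of $D$ on a vertical line now occur in the nested order of Lemma~\ref{lem:stack}. The restriction to $|y|\leq\rho$ cannot skip a generation of the nesting, since $|y|\leq\rho$ and $|y-2g|\leq\rho$ imply $|y-g|\leq\rho$.

Since $g(\pm\delta)>0$, the vertical segments $\{\pi(\theta,0)\}\times I(\theta)$ at the fourteen endpoints are pairwise disjoint. Extend the arcs slightly, shrinking the intervals $I(\theta)$ until they are very short. Join the ends, in the cyclic order of $\T$, by disjoint nowhere vertical curves that run outside a small rectangular box containing the part already built. Make these curves cross the lines $Z\times[0,1]$, and carry very short vertical intervals along them. This defines $I$ and an immersed closed curve $\pi(\cdot,0)$, with no new intersections among the vertical segments.

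Finally, extend $\pi$ along a transverse vector field that equals $\partial_y$ on the seven arcs, and reparametrize the transverse coordinate to make $\pi$ area-preserving. For small $\rho$, compactness shows that the segments $\{\pi(\theta,y)\}\times I(\theta)$ meet only in the prescribed way. Conditions (i) and (ii) follow.
\end{proof}

\subsection{Wilson plugs and stages}

Fix a smooth function $k:\R\to[0,1]$ that equals $1$ for $|s|\geq1$, vanishes only at $0$, and is flat there. Fix a smooth function $G$, flat at $0$, with $G'(y)>0$ for $y\neq0$ and $G(y)=y$ for $|y|\geq\frac12$. Here \emph{flat} means that the function and all its derivatives vanish. Let
\[
W(s,y)=k(s)\,y+(1-k(s))\,G(y),
\]
and let $T_0$ be the time-one map of $W$. It equals $R$ outside $C_0=[-2,1]\times[-\frac12,\frac12]$, so it is admissible for $[-4,4)\times[-1,1]$. We have $W_y>0$ away from the origin, and $\{W=0\}=\{y=0\}$. Hence $T_0$ fixes the origin and strictly increases $s$ at every other point. Every orbit off the line $\{y=0\}$ crosses the strip.

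\begin{defi}\label{def:stage}
A \emph{stage} is a triple $(\omega,P,D)$, consisting of a box structure and two double strips, with the following properties.
\begin{enumerate}[(S1)]
\item $P$ is modeled on $[-4,4)\times[-1,1]$, and $f_{\omega,P}=\Pi_{T_0}$ wherever $\Pi_{T_0}$ is defined.
\item The structure $\omega^\circ$ obtained from $\omega$ by the jump $\psi[T_0]^{-1}$ on $P$ is trivial.
\item $D$ is self-inserted for $\omega^\circ$. Its two closed strips lie in the interior of the set of exits of $P$. In the coordinates of $P$, each is parametrized by a map of the form $(s,y)\mapsto(\phi(s),y/\phi'(s))$.
\end{enumerate}
\end{defi}

A stage has two closed orbits $\gamma_\pm$, through the origins $0^\pm$ of $P$. Each meets $P$ only at that point.

\begin{lemma}\label{lem:stage}
If $(\omega,P,D)$ is a stage, then $\omega$ satisfies properties (1) and (2) of Theorem~\ref{thm:plug}, and $\Lambda(\omega)$ has zero volume. The set $\M(\omega)$ is the segment joining the measures carried by $\gamma_+$ and $\gamma_-$.
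\end{lemma}

\begin{proof}
An orbit coming from the bottom of $\B$ or from an exit of $P$ can next meet $P$ only at an entry $x^+$. If $y(x)\neq0$, it leaves at $x^-$, as it does for $\omega^\circ$. If $y(x)=0$, it converges to $\gamma_+$. Since $\omega^\circ$ is trivial, this proves (1). It also proves (2): by Definition~\ref{def:self}(ii) and (S3), the $\omega^\circ$-orbit of a point of $Z\times\{0\}$ passes through $P$ with $y=0$.

A point of $P$ whose $\Pi_{T_0}$-orbit reaches no exit lies on $\{y=0\}$ and converges to $0^+$ or $0^-$. Therefore every forward orbit that stays in $\B$ meets one of the two segments $\{y=0\}$ of $P$ and converges to $\gamma_+$ or $\gamma_-$. The remaining claims follow.
\end{proof}

The following amplification result is proved in Section~\ref{sec:amp}.

\begin{prop}\label{prop:amp}
Let $\psi\in\Ham((-4,-3)\times\R)$. There are an arbitrarily small $w>0$ and progressive area-preserving diffeomorphisms $T_+,T_-$ of $\R\times[-1,1]$, equal to $R$ outside $C_0$ and arbitrarily $C^\infty$-close to $T_0$, such that
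\begin{equation}\label{eq:amp}
T_+^{\,i}(x)=T_-^{\,i}(\psi_w(x))
\end{equation}
for all $x\in[-4,-3)\times[-1,1]$ and all sufficiently large $i$.
\end{prop}

\subsection{Reproduction of self-inserted strips}

We now show that one jump on a self-inserted double strip creates a whole stage inside it.

\begin{prop}\label{prop:rep}
Let $D$ be self-inserted for a trivial structure $\omega^\circ$. There is an area-preserving diffeomorphism $\widehat T$ of $\R^2$, equal to $R$ outside a compact subset of $(1,18)\times\R$, with the following property. For every small $w>0$, there are double strips $D'\subset P'\subset D$ such that
\[
\big((\omega^\circ)^{\psi[\widehat T_w]},\ P',\ D'\big)
\]
is a stage.
\end{prop}

\begin{proof}
We will slow down one level of $D$ so that it meets the face over $J_0$ twenty times in each half of its passage. These visits form the new double strip. New insertion data are marked with a tilde.

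\medskip
\emph{Step 1: the new insertion data.} Choose $0<d<\delta$ with $g=0$ on $[-d,d]$. Put
\[
u_1=-d/2,\qquad u_2=0,\qquad u_0=d/2,\qquad \tilde\delta=d/10,\qquad c=d-s_0,
\]
and let $I_j=[u_j-\tilde\delta,u_j+\tilde\delta]$. Choose $\tilde g:[-\tilde\delta,\tilde\delta]\to[0,1]$ smooth, equal to $0$ near $0$ and to $1$ near the endpoints. Set $\tilde e_j^\pm=e_0^\pm+u_j+c$. Define $\tilde s_1\in[2,3)$, $\tilde s_2\in[4,5)$ and $\tilde s_0\in[8,9)$ by
\[
\tilde s_1\equiv\tilde e_0^+,\qquad \tilde s_2\equiv\tilde e_0^-,\qquad \tilde s_0\equiv s_0+c\pmod 1.
\]
The arcs $\tilde L_j^\pm$ are disjoint subarcs of $L_0^\pm+c$, and $\tilde J_0\subset J_0+c$. So these are insertion data.

We need three smooth functions of the variable $u=s-s_0$.
\begin{itemize}
\item[-] The function $\alpha:\R\to[0,1]$ is supported in $(-1,1)$. It equals $\tilde g(u-u_j)$ on $I_j$, and $1$ on the rest of $[-\delta,\delta]$.
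\item[-] The function $\beta$ equals $1-\alpha$ on $I_0\cup I_1\cup I_2$, and $0$ elsewhere.
\item[-] The function $v:\R\to(0,1]$ equals $1$ outside a compact subset of $(-d,d)\setminus(I_0\cup I_1\cup I_2)$. It is chosen so that
\[
t(u)=\int_{-d}^u\frac{du'}{v(u')}\qquad\text{satisfies}\qquad t(u_j)=\tilde s_j,\quad t(d)=20.
\]
\end{itemize}
Such a $v$ exists because the gaps in $0<\tilde s_1<\tilde s_2<\tilde s_0<20$ exceed $1$, while those in $-d<u_1<u_2<u_0<d$ are less than $1$. Put $\tilde\rho=\frac14\min v$.

\medskip
\emph{Step 2: the coordinates and the map.} Choose a smooth function $h:\T\to\R$ that vanishes on $J_0\cup L_0^+\cup L_0^-$ and at the marked angles, and such that
\[
h(e_j^\pm+u)=6-\alpha(u)\qquad\text{for }j=1,2\text{ and }|u|\leq\delta.
\]
Denote the original coordinates of $D$ by $(s,Y)$. From now on we use the coordinates $(s,y)$, where $y=Y/w-h(s)$. The map $R$ keeps its form, and the area form is multiplied by a constant. For small $w$, the strips contain the range $|y|\leq8$. In the new coordinates,
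\begin{equation}\label{eq:kappa}
\begin{aligned}
\kappa\big((s_0+u,y)^\pm\big)&=\big(e_0^\pm+u,\ y-g(u)/w\big),\\
\kappa\big((s_j+u,y)^\pm\big)&=\big(e_j^\pm+u,\ y+\alpha(u)-6-g(u)/w\big)\qquad(j=1,2).
\end{aligned}
\end{equation}

Choose three smooth functions on $\R$ as follows.
\begin{itemize}
\item[-] $\chi\geq0$ equals $1$ on $[-2,2]$, is positive exactly on $(-4,4)$, and satisfies $|\chi'|<1$.
\item[-] $\xi\geq0$ is positive exactly on $\{\tilde\rho<|r|<4\}$, and satisfies $|\xi'|<1$.
\item[-] $\zeta$ is supported in $(-1,1)$, equals $r$ for $|r|\leq\frac14$, and satisfies $\zeta'\leq1$ and $|\zeta|\leq\frac12$.
\end{itemize}
Define
\[
K(s,y)=r+\beta(u)\,\xi(r)-(1-v(u))\,\zeta(r),\qquad\text{where }r=y+\alpha(u)\chi(y).
\]
This function has the following properties.
\begin{enumerate}[(K1)]
\item $K_y>0$, and $K=y$ outside $\{|u|<1,\ |y|<4\}$.
\item $K\geq y$. If $|u|\leq\delta$ and $K=y$, then either $|y|\geq4$, or $|y|\leq\tilde\rho$ and $u\in I_0\cup I_1\cup I_2$.
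\item On $\{|K|\leq\tilde\rho\}$ we have $K=v(u)\,(y+\alpha(u))$.
\end{enumerate}
For (K1), note that $r_y>0$, and that $\beta$ and $1-v$ have disjoint supports, so $K$ has positive derivative in $r$. For (K2), write $K-y=\alpha\chi+\beta\xi-(1-v)\zeta$. Where the last term is non-zero, we have $\alpha=\chi=1$, and so $K-y\geq\frac12$. Elsewhere in $\{|u|\leq\delta,\ |y|<4\}$, equality forces $\alpha=0$. Then $u$ lies in some $I_j$, and $\beta=1$, $r=y$ and $\xi(y)=0$. For (K3), the formula holds when $|r|\leq\tilde\rho/v$, and $K$ is monotone in $r$.

Let $T$ be the time-one map of $K$. It is admissible and progressive, it preserves $K$, and it equals $R$ where $s<6$ or $|y|\geq4$. By (K3), on $\{|K|\leq\tilde\rho\}$ the flow satisfies $\dot u=v(u)$. So $(t,K)$ are area-preserving coordinates there, and
\begin{equation}\label{eq:T}
T(t,K)=(t+1,K).
\end{equation}
Since $t=s+c$ for $u\leq-d$, a passage in this set with entry angle $\theta$ satisfies $t\equiv\theta+c$ modulo $1$.

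Let $P'$ consist of the two copies of $[s_0+3,s_0+11)\times[-7,-5]$ in $D$, with coordinates $(s-s_0-7,\ y+6)$. Let $\widehat T_w$ equal $T_0$ on this rectangle, in these coordinates, and $T$ elsewhere. It does not depend on $w$ when written in the coordinates $(s,Y/w)$, and this defines $\widehat T$.

The return map of $(\omega^\circ)^{\psi[\widehat T_w]}$ to $D$ extends $\Phi_{\widehat T_w}$. There are no face points with $s\geq s_0+3$, so (S1) holds for $P'$. Undoing the jump $\psi[T_0]$ on $P'$ leaves the total jump $\psi[T]$. It remains to check (S2) and (S3) for $(\omega^\circ)^{\psi[T]}$, whose return map to $D$ extends $\Phi_T$.

\medskip
\emph{Step 3: chains of calls are bounded.} The \emph{level} of a passage is the constant value of $K$ on it, which is also the $y$-coordinate of its entry. By \eqref{eq:kappa} and (K2), a call never raises the level. A call made over $J_1$ or $J_2$, that is, by the second line of \eqref{eq:kappa}, lowers it by at least $5$.

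We claim that three successive calls cannot all preserve the level. Such calls would all be made over $J_0$, at points where $K=y$. If the level is at least $4$ in absolute value, then $T=R$ on it. The first call then produces a passage with angle in $L_0^\pm$, which misses $J_0$, a contradiction. Otherwise, by (K2), the level is at most $\tilde\rho$ in absolute value, and each call is made at a point with $u$ in some $I_j$. There $t=\tilde s_j+(u-u_j)$. So the angle $\theta$ of the calling passage satisfies $\theta+c\in\tilde J_j$, and the angle $\theta'$ of the called passage satisfies $\theta'+c\in\tilde L_j^\pm$. By \eqref{eq:acyclic} for the new data, there are at most two such calls in a row. This proves the claim.

Calling is a closed relation on the compact annulus $E$. If there were arbitrarily long chains, there would be chains of three calls with arbitrarily small total loss of level. A limit of these would contradict the claim. So Lemmas~\ref{lem:stack} and~\ref{lem:trivial} apply to $T$, and (S2) holds.

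\medskip
\emph{Step 4: the slowed level is self-inserted.} Let $\widetilde D\subset D$ consist of the two copies of $\{-d\leq u<d,\ |K|\leq\tilde\rho\}$, with coordinates $(t,K)\in[0,20)\times[-\tilde\rho,\tilde\rho]$. Only passages with level in $[-\tilde\rho,\tilde\rho]$ meet $\widetilde D$. By \eqref{eq:T}, such a passage, with entry $(\theta,\ell)$, meets $\widetilde D$ exactly in the $\Pi_R$-passage of $(\theta+c,\ell)$, and in the same order.

Consider the calls that this passage makes. A call to a level below $-\tilde\rho$ contributes no point of $\widetilde D$, and neither do its descendants. This covers the calls over $J_1$ and $J_2$. It also covers the calls over $J_0$ with $u\notin I_0\cup I_1\cup I_2$, because there $y=K/v-1\leq-\frac34$. If $u=u_j+u'\in I_j$, then $v(u)=1$, $g(u)=0$ and $t=\tilde s_j+u'$. By \eqref{eq:kappa} and (K3), the called passage has entry $(\theta',\ell')$ with
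\[
(\theta'+c,\ \ell')=\big(\tilde e_j^\pm+u',\ K-\tilde g(u')\big).
\]
Whenever $\ell'\geq-\tilde\rho$, this is the map $\kappa$ of the new insertion data. The description of orbits in Lemma~\ref{lem:stack} now shows that $\widetilde D$ satisfies Definition~\ref{def:self}(i).

Let $\theta$ be a marked angle. By Lemma~\ref{lem:trivial}, the corresponding free entry still lies on the same orbit from $Z\times\{0\}$. Its level is $0$, since $h(\theta)=0$. So this orbit contains the entry $(\theta+c,0)^+$ of $\widetilde D$. The angle $\theta+c$ lies outside $L_0^\pm+c$, and hence outside the arcs $\tilde L_j^\pm$. This gives Definition~\ref{def:self}(ii).

\medskip
\emph{Step 5: moving the new strips into $P'$.} Let $q=(s_0+u,y)^\pm\in\widetilde D$. Put $j=1$ if the sign is $+$, and $j=2$ if it is $-$. The $\Phi_T$-orbit of $q$ goes to the entry $(e_0^\pm+u,y)^+$ and then moves by $R$. Since $e_0^\pm\equiv s_j$, the first face point that it meets is $(s_j+u,y)^+$. By \eqref{eq:kappa} and (K3), it there calls
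\[
\big(e_j^++u,\ K(q)/v(u)-6\big).
\]
The passage of this point moves by $R^{\pm1}$, and by \eqref{eq:acyclic} it meets no face point. It contains exactly one exit of $P'$, which we call $\lambda(q)$.

Let $D'=\lambda(\widetilde D)$. The arcs $L_1^+$ and $L_2^+$ are disjoint and do not contain $s_0$. So the two strips of $D'$ have disjoint closures, which lie in the interior of the set of exits of $P'$. In the coordinates of $P'$, each is parametrized by
\[
(t,K)\longmapsto\big(\text{const}+u(t),\ K/v\big).
\]
This has the form required in (S3), because $du/dt=v$.

Between $q$ and $\lambda(q)$, the orbit meets neither $\widetilde D$ nor $D'$. Hence $\lambda$ conjugates the return map of $\widetilde D$ to that of $D'$. By Step 4, $D'$ is self-inserted, and (S3) holds.
\end{proof}

\subsection{Merging the two periodic measures}

\begin{prop}\label{prop:merge}
Let $(\omega,P,D)$ be a stage. There are stages $(\omega_n,P_n,D_n)$, with $P_n\subset P$, such that:
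\begin{enumerate}[(a)]
\item $\omega_n=\omega+d\beta_n$, where $\beta_n\to0$ in $C^\infty$ and $\beta_n$ is supported in a prescribed neighborhood of $\overline P$;
\item the periods of the two closed orbits of $\omega_n$ tend to infinity;
\item the diameter of $\M(\omega_n)$ tends to zero.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:rep} to $\omega^\circ$ and $D$. The parametrizations in (S3) commute with rescaling in $y$. So, in the coordinates of $P$, the jump $\psi[\widehat T_w]$ on $D$ equals $\psi_w$ for a fixed $\psi\in\Ham((-4,-3)\times\R)$. Proposition~\ref{prop:amp} gives numbers $w_n\to0$ and maps $T_{\pm,n}\to T_0$. Let $\omega_n$ be obtained from $\omega$ by the jump that equals $T_{+,n}T_0^{-1}$ on $P^+$ and $T_{-,n}^{-1}T_0$ on $P^-$. If we use a fixed thin box, Lemma~\ref{lem:small} gives (a).

An orbit of $\omega_n$ that enters $P$ at $x^+$ crosses $P^+$ by iterating $T_{+,n}$, and then crosses $P^-$ by iterating $T_{-,n}^{-1}$. By \eqref{eq:amp}, it leaves at $\psi_{w_n}(x)^-$, having visited $P^+$ and $P^-$ the same number of times. These crossings cover $P$, since the maps are progressive. For $(\omega^\circ)^{\psi_{w_n}}$, the orbit entering at $x^+$ leaves at the same point. The two structures also have the same transitions from one crossing to the next.

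In both structures, therefore, every orbit reaches $D$ or the boundary of $\B$ in each time direction, and the transitions between the bottom, $D$ and the top are the same. Conditions (S1)--(S3), for double strips contained in $D$, depend only on these transitions. So the double strips $D_n\subset P_n\subset D$ of Proposition~\ref{prop:rep} make $\omega_n$ a stage.

Let $\gamma_n$ be either closed orbit of $\omega_n$. Let $\tau_n$ be its period and $\nu_n$ its invariant probability measure. The orbit $\gamma_n$ meets $D$ once. Apart from the changes inside its crossings of $P$, it follows a segment of an orbit of $\omega^\circ$. Since $\omega^\circ$ is trivial, the number of these crossings is bounded independently of $n$. The crossing that ends in $D$ starts at an entry with $y=O(w_n)$. The $T_0$-orbit of an entry with $y=0$ never leaves the strip, so the length of this crossing tends to infinity. This proves (b).

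Let $\mu_\pm$ and $\tau_\pm$ be the probability measures and the periods of the closed orbits $\gamma_\pm$ of $\omega$. Any limit point of $(\nu_n)$ lies in $\M(\omega)$, so it has the form $a_+\mu_++a_-\mu_-$. Let $U$ be a small disk about the origin of $\R^2$, and let $N_n^\pm$ be the number of points of $\gamma_n$ in $U^\pm\subset P$. The maps $T_{\pm,n}$ increase $s$ everywhere, and for large $n$ they increase it by a definite amount outside $U$. So each crossing has a bounded number of points outside $U^\pm$. It follows that $N_n^+-N_n^-$ is bounded.

Flow $U^\pm$ forwards for a short time $\varepsilon$. We obtain two boxes on which $\omega_n=\omega$, and whose boundaries are null for $\mu_\pm$. Their $\nu_n$-measures are $\varepsilon N_n^\pm/\tau_n$. Passing to the limit and using (b), we find $a_+/\tau_+=a_-/\tau_-$. Thus the measures of both closed orbits of $\omega_n$ converge to
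\[
\frac{\tau_+\mu_++\tau_-\mu_-}{\tau_++\tau_-}.
\]
Together with Lemma~\ref{lem:stage}, this proves (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:plug}}

Let $D_0$ be the self-inserted double strip of Lemma~\ref{lem:initial}. Proposition~\ref{prop:rep} gives a first stage with box structure $\omega_*=\sigma^{\psi[\widehat T_w]}$. Fix a compact neighborhood $\B_0$ of $\overline{D_0}$ in the interior of $\B$.

In the Fr\'echet space of smooth one-forms supported in $\B_0$, consider those $\beta$ for which $\omega_*+d\beta$ belongs to a stage with $P\subset D_0$. Let $\mathcal X$ be the intersection of the closure of this set with a small open neighborhood of $0$, on which $\omega_*+d\beta$ is nowhere zero. Then $\mathcal X$ is a non-empty Baire space. Let $\mathcal O_n\subset\mathcal X$ be the set of $\beta$ such that $\omega=\omega_*+d\beta$ has no closed orbit of period at most $n$ and satisfies
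\[
\operatorname{diam}\M(\omega)<1/n,\qquad \vol\Lambda(\omega)<1/n.
\]
The compact sets $\Lambda(\omega)$ and $\M(\omega)$ depend upper semicontinuously on $\omega$, and a limit of closed orbits of bounded period is a closed orbit. So $\mathcal O_n$ is open. It is dense by Lemma~\ref{lem:stage} and Proposition~\ref{prop:merge}.

Choose $\beta\in\bigcap_n\mathcal O_n$, as close to $0$ as we wish, and put $\omega=\omega_*+d\beta$. An orbit running from the bottom to the top persists under perturbation and varies continuously. Since $\omega$ is a limit of stages, it inherits (1) and (2) from Lemma~\ref{lem:stage}. By (2), the set $\Lambda(\omega)$ is non-empty, so it carries an invariant probability measure. Property (3) now follows from the definition of the sets $\mathcal O_n$.

Finally, suppose that $\B$ is a flow box in a hypersurface $M$ of $(N,\Omega)$. The structure $\omega_*$ has the form \eqref{eq:jump} in a thin box over $\overline{D_0}$ that does not depend on $w$, and $\sup|H|=O(w)$. By the coisotropic neighborhood theorem \cite{Go}, near this box $\Omega=\sigma|_{D_0}-dr\wedge d\zeta$, where $r$ is a normal coordinate. For small $w$, replace the thin box by the graph $\{r=H\}$. This gives an embedding $e_*$ of $M$, $C^0$-close to the inclusion, that induces $\omega_*$ on $\B$.

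Extend $\beta$ from $e_*(M)$ to a $C^1$-small smooth one-form $\bar\beta$ on $N$. We take it supported near $e_*(\B_0)$ and vanishing near $M\setminus\B$. Moser's argument gives a diffeomorphism $\varphi$ with $\varphi^*\Omega=\Omega+d\bar\beta$, which is $C^0$-close to the identity and equals the identity outside the support of $\bar\beta$. The embedding $\varphi\circ e_*$ has the required properties. \qed

\section{Energy surfaces with few ergodic measures}\label{sec:main}

\subsection{Invariant measures after inserting the plug}

Let $\omega_0$ be a Hamiltonian structure on a closed three-manifold $M$, and let $(\B,\sigma)\subset(M,\omega_0)$ be a flow box. Extend $dz\wedge\sigma$ to a volume form on $M$, and let $m$ be the normalized volume. Let $\omega$ be obtained from $\omega_0$ by inserting the plug of Theorem~\ref{thm:plug} in $\B$. Write $\Lambda$ for the invariant set of the plug and $\mu$ for its invariant probability measure.

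\begin{lemma}\label{lem:insert}
Suppose that $\omega_0$ has finitely many ergodic measures, namely $m$, some measures $\mu_1,\dots,\mu_l$ supported on compact sets of zero volume disjoint from $\B$, and some measures carried by closed orbits through $Z\times\{0\}$. Then the ergodic measures of $\omega$ are exactly $m,\mu,\mu_1,\dots,\mu_l$.
\end{lemma}

\begin{proof}
Let $\nu$ be a finite $X_\omega$-invariant measure with $\nu(\Lambda)=0$. A recurrent point whose forward or backward orbit stays in $\B$ belongs to $\Lambda$. By Poincar\'e recurrence, $\nu$-almost every point of $\B$ therefore lies on a segment running from the bottom to the top. Near the bottom, $\nu$ is a product $\hat\nu\otimes dz$, and $\hat\nu$ determines $\nu|_\B$. By property (1), $\nu$ equals the same product near the top. Hence
\[
\nu_0=\nu|_{M\setminus\B}+(\hat\nu\otimes dz)|_\B
\]
is a finite $X_{\omega_0}$-invariant measure. The assignment $\nu\mapsto\nu_0$ is linear and injective, and it fixes $m,\mu_1,\dots,\mu_l$.

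By property (2), $\hat\nu(Z)=0$. So $\nu_0$ gives no mass to the closed orbits through $Z\times\{0\}$, and it is a non-negative combination of $m,\mu_1,\dots,\mu_l$. By injectivity, $\nu$ is the same combination. Thus every ergodic measure of $\omega$ is among $m,\mu,\mu_1,\dots,\mu_l$.

The measures $\mu$ and $\mu_i$ are ergodic. They live on a set of zero volume, so $m$ has an ergodic component different from all of them. This component can only be $m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $M_0$ be the hypersurface of Theorem~\ref{thm:three}. A generic embedded arc joining its two closed orbits is nowhere tangent to the flow. Extend it slightly and thicken it to a transverse disk. By Moser's theorem, this disk is symplectomorphic to a round disk $\D$. Flowing it for a short time gives a flow box $\B$. Let $Z\subset\D$ consist of one point on each closed orbit.

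Insert the plug of Theorem~\ref{thm:plug}. We obtain an embedded three-sphere $M\subset\R^4$. By Lemma~\ref{lem:insert} with $l=0$, its ergodic measures are exactly $m$ and $\mu$. Neither is carried by a closed orbit, so there are no closed orbits. Every minimal set is the support of an ergodic measure. The support of $m$ is $M$, which is not minimal because it contains $\Lambda$. Hence the support of $\mu$ is the only minimal set.

For $k>2$, insert $k-2$ further plugs, one at a time. Place each in a flow box disjoint from the invariant sets of the earlier plugs, with an arbitrary choice of $Z$. By Lemma~\ref{lem:insert}, each insertion adds exactly one ergodic measure, and this measure is not carried by a closed orbit. \qed

\section{Amplification in a degenerate Wilson plug}\label{sec:amp}

It remains to prove Proposition~\ref{prop:amp}. As explained in the introduction, the use of slow regions and shears follows the same principle as \cite{GMPR}.

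\subsection{Factorization into shears}

Let $\A=\T\times(-a,a)$. In this subsection $\tau>0$ is a small parameter, and $O(\tau^p)$ refers to every $C^r$ norm. The implied constants, and the compact subsets of $\A$ that contain the supports, depend neither on $\tau$ nor on the factor under consideration.

\begin{lemma}\label{lem:factor}
Let $\psi\in\Ham(\A)$ and $N\geq1$. For all small $\tau$, the map $\psi$ is a product of at most $\tau^{-2}$ maps, each of one of the following two kinds:
\begin{enumerate}[(a)]
\item $V^{-1}UV$, where $U$ and $V$ are the time-one maps of Hamiltonians $A(y)$ and $B(s)$ of size $O(\tau^{1/3})$, and both $A$ and $A\circ V$ are compactly supported in $\A$;
\item the time-one map of a time-dependent Hamiltonian of size $O(\tau^N)$, compactly supported in $\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $\phi\in\Ham(\A)$ has \emph{order $p$} if $\phi-\id=O(\tau^p)$. By subdividing an isotopy, we can write $\psi$ as a product of $O(\tau^{-1})$ maps of order $1$. We claim that a map of order $p\geq1$ is a product of $O(\tau^{-1/2})$ maps of kind (a) and one map of order $4p/3$. The lemma follows by applying this claim a fixed finite number of times, and then Lemma~\ref{lem:small}.

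Let $\phi$ have order $p$. By Lemma~\ref{lem:small},
\[
\phi=\id+\tau^pX_H+O(\tau^{2p}),
\]
where $H=O(1)$ is autonomous and compactly supported. Expand $H$ in a real Fourier series
\[
H=a_0(y)+\sum_{j\geq1}a_j(y)B_j''(s),
\]
where the $B_j''$ are the usual sines and cosines, in order of frequency. Every $C^r$ norm of $a_j$ decays faster than any power of $j$, uniformly.

Choose $\chi_0,\chi_1,\chi_2\in C_c^\infty(-a,a)$ with disjoint supports, such that $\chi_0=1$ on the supports of all the $a_j$, and $\int\chi_1=\int\chi_2=1$. Define $A_j$ and $C$ in $C_c^\infty(-a,a)$ by
\[
A_j'=a_j-\Big(\int a_j\Big)\chi_1,\qquad C'=\chi_0-\Big(\int\chi_0\Big)\chi_2.
\]
Then $A_j'C'=a_j$, so the iterated Poisson bracket satisfies $\{A_j,\{C,B_j\}\}=a_jB_j''$.

Countably many rapidly decreasing sequences are dominated, up to constant factors, by a single rapidly decreasing sequence. So there is a rapidly decreasing sequence $\lambda_j>0$ with $\|A_j\|_{C^r}\leq C_r\lambda_j^3$ for all $r$ and $j$. The functions $\lambda_j^{-2}A_j$, $\lambda_jC$ and $\lambda_jB_j$ then have uniformly summable $C^r$ norms, for every $r$.

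Let $\Gamma_j(\varepsilon)$ be the double commutator $[U_1,[U_2,V]]$ of the time-$\varepsilon$ maps $U_1,U_2,V$ of these three functions. Replacing it by its inverse if necessary, we have
\[
\Gamma_j(\varepsilon)=\id+\varepsilon^3X_{a_jB_j''}+O(\varepsilon^4).
\]
Let $\Gamma(\varepsilon)$ be the product of the $\Gamma_j(\varepsilon)$ with $j\leq\tau^{-1/2}$. It is the time-one map of a time-dependent vector field $\varepsilon Y_t$, where $Y_t$ does not depend on $\varepsilon$. By summability, $\int_0^1\|Y_t\|_{C^r}\,dt$ is uniformly bounded for every $r$. So $\Gamma$ is uniformly bounded in $C^\infty$, jointly in $\varepsilon$ and the point. Taylor's formula then gives, with a uniform remainder,
\[
\Gamma(\varepsilon)=\id+\varepsilon^3\sum_{1\leq j\leq\tau^{-1/2}}X_{a_jB_j''}+O(\varepsilon^4).
\]

Take $\varepsilon=\tau^{p/3}$. Since $[U_2,V]=U_2\cdot VU_2^{-1}V^{-1}$, each $\Gamma_j(\varepsilon)$ is a product of six maps of kind (a). The time-one map $U_0$ of $\tau^pa_0$ is also of kind (a). The omitted tail of the Fourier series is smaller than any power of $\tau$. Hence $(U_0\Gamma(\varepsilon))^{-1}\phi$ has order $4p/3$, which proves the claim.
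\end{proof}

\subsection{Proof of Proposition~\ref{prop:amp}}

Fix $r\geq1$. It suffices to make $T_\pm$ arbitrarily $C^r$-close to $T_0$.

\medskip
\emph{Step 1: flattening.} Let $\chi:\R\to[0,1]$ be smooth and even, equal to $1$ on $[-1,1]$, supported in $(-2,2)$, and non-increasing on $[0,\infty)$. For $0<\eta<\frac14$, set
\[
k_\eta(s)=(1-\chi(s/\eta))\,k(s),\qquad G_\eta(y)=(1-\chi(y/\eta))\,G(y).
\]
These functions vanish on $[-\eta,\eta]$, and $G_\eta'\geq0$. By flatness, they converge to $k$ and $G$ in $C^\infty$ as $\eta\to0$. Fix $\eta$ so small that this change is negligible, and put $a=\eta/4$.

Identify $[-4,-3)$ with $\T$. Since $(\psi_{w'})_w=\psi_{w'w}$, we may assume that $\psi\in\Ham(\A)$. Put
\[
\ell=\tau^3,\qquad \delta=\ell^{\,r+2},\qquad w=\delta^{\,r+2},
\]
and fix $N$ with $\tau^N\leq w^{r+1}$. Apply Lemma~\ref{lem:factor}, and split each factor $V^{-1}UV$ into its three terms. This gives
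\[
\psi=\phi_n\circ\dots\circ\phi_1,\qquad n\leq3\tau^{-2}.
\]
Each $\phi_i$ is a \emph{vertical shear} $V^{\pm1}$, a \emph{twist} $U$, or a \emph{remainder} of kind (b). Let $F_i$ be its Hamiltonian. We suppress its dependence on time.

\medskip
\emph{Step 2: opening the plug.} For small $\tau$, choose intervals $S_1<\dots<S_n$ in $(-\eta,\eta)$, of length $\ell$ and separated by gaps of length at least $\ell$. Put $c_i=\delta$ if $\phi_i$ is a vertical shear, and $c_i=w$ otherwise. Choose a smooth function $c:\R\to[w,\delta]$ that equals $c_i$ on $S_i$ and satisfies $\|c\|_{C^{r+1}}=O(\delta\ell^{-r-1})=O(\ell)$. Define
\[
\tilde k=k_\eta+(1-k_\eta)\,c,\qquad \widetilde W(s,y)=\tilde k(s)\,y+(1-\tilde k(s))\,G_\eta(y).
\]
Let $\widetilde T$ be the time-one map of $\widetilde W$. It is $C^r$-close to $T_0$ and equals $R$ outside $C_0$. It is progressive, because $\widetilde W_y\geq\tilde k\geq w$.

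Each $\widetilde T$-orbit contains exactly one point $(\theta,Y)$ with $\theta\in[-4,-3)$. We use $(\theta,\hat y)=(\theta,Y/w)$ as coordinates on the annulus of orbits. An orbit with $|\hat y|\leq\eta$ stays in $\{|y|\leq\eta\}$, where $\widetilde W=\tilde k(s)y$ and $\dot s=\tilde k(s)$. For such orbits, the orbit through $(s,y)$ has coordinates
\begin{equation}\label{eq:orbit}
\theta=t(s):=\int_{-4}^s\frac{ds'}{\tilde k(s')}\pmod 1,\qquad \hat y=\frac{\tilde k(s)\,y}{w},
\end{equation}
and $dy\wedge ds=w\,d\hat y\wedge d\theta$.

\medskip
\emph{Step 3: inserting one factor.} On $S_i\times[-\eta,\eta]$, the flow of $\widetilde W$ is a horizontal translation with speed $c_i$. On this rectangle, set
\[
\widehat F_i(s,y)=w\,\chi(2y/\eta)\,F_i\big(t(s),\,c_iy/w\big).
\]
This function is $c_i$-periodic in $s$, and we extend it periodically to $\R\times[-\eta,\eta]$. Its time-one map commutes with the translation $R_i(s,y)=(s+c_i,y)$. It therefore induces a diffeomorphism $\hat\phi_i$ of the annulus of $\widetilde T$-orbits, which fixes the orbits that miss the rectangle.

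Let $\vartheta_i(s)$ increase from $0$ to $1$ across the middle third of $S_i$, with $\|\vartheta_i\|_{C^j}=O(\ell^{-j})$. The $C^{r+1}$ norm of $\vartheta_i\widehat F_i$ is
\[
\begin{cases}
O(w\,\delta^{-r-1})&\text{for a vertical shear},\\
O(w\,\ell^{-r-1})&\text{for a twist},\\
O(w\,\tau^Nw^{-r-1})&\text{for a remainder}.
\end{cases}
\]
In the first case we used that $F_i$ depends only on its first variable. In the second we used that it depends only on its second variable, and that $c_i=w$. In all cases the norm is $O(\delta)$. So the time-one map $H_i$ of $\vartheta_i\widehat F_i$ is $O(\delta)$-close to the identity in $C^r$.

The map $H_iR_iH_i^{-1}$ equals $R_i$ near $|y|=\eta$, and also when $s$ is outside an $O(\delta)$-neighborhood of the middle third of $S_i$. Since $\delta/\ell\to0$, we may replace $\widetilde T$ by $H_iR_iH_i^{-1}$ on the remaining part of the rectangle. We call this \emph{inserting the $i$-th factor}. It changes the map by $O(\delta)$ in $C^r$. The map remains progressive, because $s\circ H_i$ is increasing in $s$.

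The orbits of $H_iR_iH_i^{-1}$ are the images under $H_i$ of the orbits of $R_i$. So an orbit that arrives along the $\widetilde T$-orbit $o$ leaves along the $\widetilde T$-orbit $\hat\phi_i(o)$. By \eqref{eq:orbit}, we have $\widehat F_i=wF_i(\theta,\hat y)$ where $|\hat y|\leq2a$. For a twist or a remainder, it follows that $\hat\phi_i=\phi_i$ on the whole annulus of orbits. For a vertical shear and small $\tau$, it follows that $\hat\phi_i=\phi_i$ on $\{|\hat y|\leq\frac32a\}$.

\medskip
\emph{Step 4: conclusion.} Let $T_+$ be obtained from $\widetilde T$ by inserting all the factors, and $T_-$ by inserting only the vertical shears. The insertions have disjoint supports. So for small $\tau$, the maps $T_\pm$ are progressive, equal to $R$ outside $C_0$, and $C^r$-close to $T_0$.

Let $\Sigma_i$ be the composition, in order, of those $\hat\phi_j$ with $j<i$ for which $\phi_j$ is a vertical shear. Crossing the strip with $T_+$ and returning with $T_-^{-1}$ acts on the annulus of orbits by
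\[
\Sigma_{n+1}^{-1}\circ\hat\phi_n\circ\dots\circ\hat\phi_1=\prod_i\Sigma_i^{-1}\phi_i\Sigma_i.
\]
Here the product runs over the twists and remainders, with larger indices on the left.

The vertical shears occur in cancelling pairs. So on $\A$, the map $\Sigma_i$ is the identity if $\phi_i$ is a remainder, and equals $V$ if $\phi_i$ is the middle term of $V^{-1}UV$. In both cases the support of $\phi_i$ is contained in $\Sigma_i(\A)$. The conjugates $\Sigma_i^{-1}\phi_i\Sigma_i$ are therefore exactly the factors given by Lemma~\ref{lem:factor}. Their product is $\psi$ in the coordinates $(\theta,\hat y)$, that is, $\psi_w$ in the coordinates $(\theta,Y)$.

Thus, for each $x\in[-4,-3)\times[-1,1]$, there is an integer $j(x)$ such that
\[
T_+^{\,i}(x)=R^{\,j(x)}\,T_-^{\,i}(\psi_w(x))
\]
for all large $i$, uniformly in $x$. The function $j$ is continuous, and it vanishes where $|y|=1$. So it vanishes identically, which proves \eqref{eq:amp}. \qed

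\end{document}
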